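\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Decay of infinite energy planar flows]{Decay of infinite energy planar flows via weighted smoothing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the large time behavior of planar Navier--Stokes flows with large, slowly decaying data. The velocity tends uniformly to zero for every datum in $L^p(\R^2)$, $2<p\le 4$, and so does the vorticity when $2<p\le 6$. For bounded data whose energy in the ball of radius $R$ is $O(R^\beta)$, we find the optimal local rate, $t^{(\beta-1)/(2-\beta)}$. In particular, energy $o(R)$ forces the fluid to return to rest locally, and energy $O(R)$ does not. The upper bounds come from a weighted smoothing estimate that holds at any Reynolds number. The lower bounds come from viscous dipoles.
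\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For a divergence free vector field $u_0$ on $\R^2$, let $u$ be the solution of
\begin{equation}\label{eq:NS}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla P=0,\qquad \dv u=0,\qquad u(0,\cdot)=u_0,
\end{equation}
and let $\omega=\partial_1u_2-\partial_2u_1$ be its vorticity. We work with mild solutions. They exist for all time when $u_0\in L^p(\R^2)$, $2\le p\le\infty$ (see \cite{GMS} and Section \ref{sec:prelim}). Our question is how much decay of $u_0$ at infinity is needed for $u(t)$ to tend to zero as $t\to\infty$.

A great deal is known when $u_0$ is at most critical for the scaling of \eqref{eq:NS}, which means roughly that it decays like $1/|x|$. We refer to \cite{Kato} for finite energy, to \cite{CL}, \cite{GW} for integrable vorticity, and to \cite{GP}, \cite{Germain} for scale invariant spaces of Besov and $BMO^{-1}$ type. All these data satisfy $\|e^{t\Delta}u_0\|_\infty\lesssim t^{-1/2}$. At the other end, for data that are merely bounded, the work of Zelik \cite{Zelik} and Gallay \cite{Gallay} gives
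\begin{equation}\label{eq:linear}
\|u(t)\|_\infty\le C\|u_0\|_\infty\big(1+t\|u_0\|_\infty^2\big).
\end{equation}
These papers raise the question of bounds that are uniform in time. Such bounds were obtained in \cite{GS} for flows that are periodic in one direction. Between the two ends, we know of no result showing that all solutions with data in $L^p(\R^2)$ decay, or even stay bounded, for a single $p>2$.

The obstacle can be read from the quantity
\[
\int_{B(x,R)}|u_0|^2 ,
\]
which is scale invariant and is the square of the Reynolds number at scale $R$. For $u_0\in L^p$ it may grow almost like $R^{2-4/p}$. So the flow is more and more nonlinear at the scales that matter for large times. Local energy estimates remain available (\cite{Basson}, \cite{FL1}, \cite{FL2}). But the usual ways of turning them into pointwise decay, by Duhamel's formula or by $\eps$-regularity as in \cite{BT}, require the scale invariant energy to be small.

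On the other hand, the vorticity solves a diffusion equation with a divergence free drift. The smoothing estimate of Nash \cite{Nash} for such an equation does not see the size of the drift. We shall localize this fact with a Muckenhoupt weight adapted to the ball $B(0,R)$. If $\E$ is the weighted energy of the data, the drift produced by the weight turns out to be harmless up to time $R^2/(1+\E)$. This is the same time up to which the weighted energy is controlled. We obtain in this way a pointwise bound that is linear in $\E^{1/2}$, however large $\E$ is. It remains to choose $R$ as a function of $t$.

For data with energy $O(R^\beta)$ in $B(0,R)$, this gives the rate $t^{(\beta-1)/(2-\beta)}$. When $\beta>0$, it is worse than the rate $t^{(\beta-2)/4}$ of the heat equation. We shall prove that the loss is real. A vortex dipole of energy $R^\beta$ and size $\rho$ has speed $R^{\beta/2}/\rho$ and survives for a time $\rho^2$. If $\rho=R^{1-\beta/2}$, it can start at distance $R$ and reach the origin at time $R^{2-\beta}$, with speed $R^{\beta-1}$.

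To make this rigorous, we have to follow a dipole for a fixed fraction of its viscous lifetime, in the presence of the remains of earlier ones. Dolce and Gallay \cite{DG} give a much more precise description of a single dipole, on a somewhat shorter time interval. We use instead two classical tools from the inviscid theory. One is that large energy forces vorticity to concentrate, as in Turkington \cite{Turk}. The other is that nonnegative vorticity in a half-plane drifts in a fixed direction, as in Iftimie, Sideris and Gamblin \cite{ISG} (see also \cite{ILN}).

The consequences for Lebesgue and amalgam spaces are derived in Section \ref{sec:amalgam}.

\section{Main results}\label{sec:main}

All initial data are divergence free. No smallness is assumed anywhere.

\begin{theorem}\label{thm:Lp}
Let $2<p<\infty$ and $u_0\in L^p(\R^2)$.
\begin{enumerate}
\item[$(a)$] For all $t>0$, with $C$ depending only on $p$,
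\[
\|u(t)\|_\infty+t^{1/2}\|\omega(t)\|_\infty\le C\Big(\|u_0\|_p\,t^{-1/p}+\|u_0\|_p^{p/2}\,t^{p/4-1}\Big).
\]
\item[$(b)$] The left hand side is $o(t^{p/4-1})$ as $t\to\infty$. In particular, $\|u(t)\|_\infty\to0$ if $p\le4$, and $\|\omega(t)\|_\infty\to0$ if $p\le6$.
\end{enumerate}
\end{theorem}

For the local behavior, the relevant condition is
\begin{equation}\label{eq:growth}
\int_{B(0,r)}|u_0|^2\le A\,r^\beta\qquad\text{for all }r\ge1 .
\end{equation}
We set
\[
a(\beta):=\frac{\beta-1}{2-\beta}.
\]

\begin{theorem}\label{thm:local}
Let $0<\beta<2$, $A\ge1$, and let $u_0\in L^\infty(\R^2)$ satisfy \eqref{eq:growth}.
\begin{enumerate}
\item[$(a)$] For $t\ge1$ and $|x|\le t^{1/(2-\beta)}$, with $C$ depending only on $\beta$,
\[
|u(t,x)|+t^{1/2}|\omega(t,x)|\le C A^{1/(2-\beta)}\,t^{a(\beta)} .
\]
\item[$(b)$] If $\int_{B(0,r)}|u_0|^2=o(r^\beta)$ as $r\to\infty$, then the left hand side is $o(t^{a(\beta)})$ as $t\to\infty$, locally uniformly in $x$.
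\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:sharp}
The exponent $a(\beta)$ is optimal, in the following sense.
\begin{enumerate}
\item[$(a)$] Let $0<\beta<2$. There are $A,c>0$ such that, for every $T$, some smooth bounded $u_0$ satisfying \eqref{eq:growth} has $|u(t,0)|\ge c\,t^{a(\beta)}$ at some time $t\ge T$.
\item[$(b)$] Let $0<\beta\le1$. There is a single smooth bounded $u_0$, satisfying \eqref{eq:growth} for some $A$, such that
\[
\limsup_{t\to\infty}\,t^{-a(\beta)}|u(t,0)|>0 .
\]
\end{enumerate}
\end{theorem}

Taking $\beta=1$ in the last two theorems identifies the threshold for the return to rest.

\begin{corollary}\label{cor:threshold}
If $u_0$ is bounded and $\int_{B(0,r)}|u_0|^2=o(r)$, then $u(t)\to0$ locally uniformly as $t\to\infty$. This is false if $o(r)$ is replaced by $O(r)$.
\end{corollary}

All the upper bounds follow from one estimate. For $0<\gamma<2$ and $R>0$, let
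\[
w_R(x):=\big(1+|x|^2/R^2\big)^{-\gamma/2},\qquad \E(R):=\int_{\R^2}|u_0|^2\,w_R\,dx .
\]

\begin{theorem}\label{thm:smoothing}
Let $0<\gamma<2$. There are $c,C>0$, depending only on $\gamma$, with the following property. If $u_0\in L^\infty(\R^2)$, $\E(R)<\infty$ and $0<t\le cR^2/(1+\E(R))$, then
\[
|u(t,x)|+t^{1/2}|\omega(t,x)|\le C\left(\frac{\E(R)}{t\,w_R(x)}\right)^{1/2},\qquad x\in\R^2 .
\]
\end{theorem}

\section{Weights and mild solutions}\label{sec:prelim}

We first recall the facts that we need. Write $\langle x\rangle=(1+|x|^2)^{1/2}$. For $0\le s<2$, the weight $\langle x\rangle^{-s}$ belongs to the Muckenhoupt class $A_1(\R^2)$. Hence the Riesz transforms $\mathcal R_i$ are bounded on $L^q(\langle x\rangle^{-s}dx)$ for all $1<q<\infty$ (\cite{CF}, \cite[Chapter 7]{Duo}). We also use the Gagliardo--Nirenberg inequalities
\begin{equation}\label{eq:GN}
\|f\|_s\le C_s\|f\|_2^{2/s}\|\nabla f\|_2^{1-2/s},\qquad 2\le s<\infty .
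\end{equation}

A mild solution of \eqref{eq:NS} is a solution of
\begin{equation}\label{eq:mild}
u(t)=e^{t\Delta}u_0-\int_0^te^{(t-s)\Delta}\,\mathbb P\dv(u\otimes u)(s)\,ds ,
\end{equation}
where $\mathbb P$ is the Leray projection. The kernel of $e^{t\Delta}\mathbb P\dv$ is bounded by $C(t^{1/2}+|x|)^{-3}$. The following is known; see \cite{GIM}, \cite{GMS}, \cite{Gallay} for $(i)$, and \cite{Kato}, \cite{Giga} for $(ii)$ and $(iii)$.

\begin{proposition}\label{prop:known}\
\begin{enumerate}
\item[$(i)$] For $u_0\in L^\infty$, there is a unique mild solution that is bounded on $(0,T)\times\R^2$ for every $T$. It satisfies \eqref{eq:linear} and is smooth for $t>0$. Each of its derivatives is bounded on $[\tau,T]\times\R^2$, $\tau>0$, in terms of $\tau$, $T$ and an upper bound for $\|u_0\|_\infty$.
\item[$(ii)$] If $u_0\in H^k$ for all $k$, then $u\in C^1([0,\infty);H^k)$ for all $k$, and $P=\sum_{i,j}\mathcal R_i\mathcal R_j(u_iu_j)$.
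\item[$(iii)$] For $u_0\in L^p$, $2<p<\infty$, there is a unique local mild solution in $C([0,T];L^p)$. It is bounded on $[\tau,T]\times\R^2$ for $\tau>0$, so that it extends to all times by $(i)$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:stability}
Let $u_0^k$ be bounded in $L^\infty$ and converge a.e.\ to $u_0$. Then the solutions $u^k$ converge to $u$, with all derivatives, locally uniformly in $(0,\infty)\times\R^2$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:known} $(i)$, each subsequence has a further subsequence that converges in this sense. The limit is bounded on each strip $(0,T)\times\R^2$, and it satisfies \eqref{eq:mild} by dominated convergence. By uniqueness, it is $u$.
\end{proof}

Finally, we recall Nash's estimate (\cite{Nash}, \cite{CL}). Let $v$ be smooth, bounded and divergence free, and let $\partial_t\zeta+v\cdot\nabla\zeta=\nu\Delta\zeta$ on $\R^2$ with $\zeta(0)\in C_c^\infty$. Then
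\begin{equation}\label{eq:Nash}
\|\zeta(t)\|_\infty\le C(\nu t)^{-1}\|\zeta(0)\|_1 ,
\end{equation}
where $C$ is an absolute constant.

\section{The smoothing estimate}\label{sec:smoothing}

In the next two lemmas, $R=1$ and $u_0\in C_c^\infty$. Constants depend only on $\gamma$. We set $w=w_1$, $\E=\E(1)$, and
\[
\sigma:=w^{1/2},\qquad h:=\nabla\log\sigma,\qquad f:=\sigma u,\qquad Y(t):=\|f(t)\|_2^2,\qquad D(t):=\int|\nabla u(t)|^2w .
\]
Since $\gamma<2$, we have
\begin{equation}\label{eq:h}
|h|\le\langle x\rangle^{-1}\le\sigma\le1,\qquad |\nabla h|\le C,\qquad |\nabla w|\le2\sigma^3,\qquad|\Delta w|\le Cw .
\end{equation}
The first lemma is a weighted energy estimate of the type found in \cite{Basson}, \cite{FL1}, \cite{FL2}. We include the proof because we need the precise lifespan.

\begin{lemma}\label{lem:energy}
There is $c\in(0,1]$ such that
\[
Y(t)+\int_0^tD(s)\,ds\le2\E\qquad\text{for }0\le t\le\frac{c}{1+\E} .
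\]
\end{lemma}

\begin{proof}
Multiplying \eqref{eq:NS} by $2uw$ and integrating, we get
\[
Y'+2D=\int|u|^2\Delta w+\int(|u|^2+2P)\,u\cdot\nabla w\le CY+C\int\big(|f|^2+|P|w\big)|f| .
\]
Choose $1<q<2$ with $\gamma q<2$. Then $w^q\in A_1$, so $\|Pw\|_q\le C\||u|^2w\|_q=C\|f\|_{2q}^2$. By H\"older's inequality and \eqref{eq:GN}, the last integral is at most
\[
C\|f\|_{2q}^2\|f\|_{q'}\le C\|f\|_2^2\|\nabla f\|_2\le CY\big(D^{1/2}+Y^{1/2}\big).
\]
Therefore $Y'+D\le CY(1+Y)$. As long as $Y\le2\E$, this gives
\[
Y(t)+\int_0^tD\le\E+Ct\,\E(1+\E).
\]
The right hand side is at most $3\E/2$ if $c$ is small, and we conclude by continuity.
\end{proof}

The second lemma is proved by Moser's iteration \cite{Moser}. The point is that the constant does not depend on $\E$.

\begin{lemma}\label{lem:vorticity}
For $0<t\le c/(1+\E)$, we have $\|\sigma\omega(t)\|_\infty\le C\E^{1/2}/t$.
\end{lemma}

\begin{proof}
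Let $\theta=\sigma\omega$. From $\partial_t\omega+u\cdot\nabla\omega=\Delta\omega$, we obtain
\[
\partial_t\theta+(u+2h)\cdot\nabla\theta-\Delta\theta=\big(u\cdot h+|h|^2-\dv h\big)\theta .
\]
By \eqref{eq:h}, $|u\cdot h|\le|f|$. Let $q\ge2$ be an even integer and $g=|\theta|^{q/2}$. Multiply the equation by $q\theta^{q-1}$ and integrate. The term $u\cdot\nabla\theta$ disappears because $\dv u=0$, and we find
\[
\frac{d}{ds}\|g\|_2^2+\frac{4(q-1)}{q}\|\nabla g\|_2^2\le Cq\int(1+|f|)\,g^2 .
\]
By \eqref{eq:GN},
\[
\int|f|g^2\le Y^{1/2}\|g\|_4^2\le CY^{1/2}\|g\|_2\|\nabla g\|_2 .
\]
On $[0,t]$, Lemma \ref{lem:energy} gives $1+Y\le2(1+\E)\le2/t$. Since $4(q-1)/q\ge2$, it follows that
\begin{equation}\label{eq:g}
\frac{d}{ds}\|g\|_2^2+\|\nabla g\|_2^2\le\frac{Cq^2}{t}\|g\|_2^2\qquad\text{on }[0,t].
\end{equation}

For $k\ge0$, set $q_k=2^{k+1}$, $t_k=(1-2^{-k})t/2$ and
\[
M_k:=\left(\frac1{t^2}\int_{t_k}^t\int_{\R^2}|\theta|^{q_k}\right)^{1/q_k}.
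\]
Take $q=q_k$. Multiply \eqref{eq:g} by a function of time that vanishes at $t_k$, equals $1$ after $t_{k+1}$, and has slope at most $2^{k+2}/t$. Integrating, we get
\[
\sup_{[t_{k+1},t]}\|g\|_2^2+\int_{t_{k+1}}^t\|\nabla g\|_2^2\le\frac{C4^k}{t}\int_{t_k}^t\|g\|_2^2=C4^k\,t\,M_k^{q_k}.
\]
Then \eqref{eq:GN} with $s=4$ yields
\[
M_{k+1}^{2q_k}=\frac1{t^2}\int_{t_{k+1}}^t\|g\|_4^4\le C16^kM_k^{2q_k}.
\]
The product of the numbers $(C16^k)^{1/(2q_k)}$ converges, so $M_k\le CM_0$ for all $k$. Letting $k\to\infty$, we see that $|\theta|\le CM_0$ on $[t/2,t]\times\R^2$. Finally, $\omega^2\le2|\nabla u|^2$, so $M_0^2\le4\E/t^2$ by Lemma \ref{lem:energy}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smoothing}}
The scaling $u\mapsto Ru(R^2t,Rx)$ turns $\E(R)$ into $\E(1)$. So we may assume that $R=1$.

Suppose first that $u_0\in C_c^\infty$. The bound for $\omega$ is Lemma \ref{lem:vorticity}. For the velocity, note that $\partial_{\bar z}(u_1-iu_2)=-i\omega/2$. Apply the Cauchy--Pompeiu formula on the discs $B(x,s)$ and average over $0<s<r$. This gives
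\[
|u(t,x)|\le\frac1{\pi r^2}\int_{B(x,r)}|u(t)|+r\sup_{B(x,r)}|\omega(t)| .
\]
Take $r=t^{1/2}\le1$. On $B(x,r)$, the function $\sigma$ is comparable to $\sigma(x)$. Thus, by the two lemmas,
\[
\sigma(x)|u(t,x)|\le C\frac{Y(t)^{1/2}}{r}+Cr\frac{\E^{1/2}}{t}\le C\left(\frac{\E}{t}\right)^{1/2}.
\]

For general $u_0$, write $u_0=\nabla^\perp\psi$ with $\psi$ Lipschitz. Let $\chi\in C_c^\infty(B(0,2))$ equal $1$ on $B(0,1)$, and let $c_k$ be the mean of $\psi$ on the annulus $S_k=\{k\le|x|\le2k\}$. The fields
\[
v^k:=\nabla^\perp\big(\chi(\cdot/k)(\psi-c_k)\big)
\]
are divergence free, compactly supported and bounded by $C\|u_0\|_\infty$. The weight $w$ is comparable to a constant on $S_k$. Hence, by Poincar\'e's inequality,
\[
\|v^k-\chi(\cdot/k)u_0\|_{L^2(w)}\le C\|u_0\mathbf 1_{S_k}\|_{L^2(w)}\longrightarrow0 .
\]
After mollifying and extracting a subsequence, we obtain data in $C_c^\infty$ that are bounded in $L^\infty$ and converge to $u_0$ both a.e.\ and in $L^2(w)$. By Lemma \ref{lem:stability}, the estimate passes to the limit for $t<c/(1+\E)$. It holds at the endpoint by continuity.
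\qed

\subsection{Proof of Theorem \ref{thm:local}}
We record the choice of $R$ in a form that will be used again.

\begin{lemma}\label{lem:choice}
Let $0<\beta<2$, $A>0$, $t>0$, $x_0\in\R^2$, and
\[
R_0:=\max\big\{t^{1/2},(At)^{1/(2-\beta)}\big\}.
\]
Assume that $u_0\in L^\infty$ and that $\int_{B(x_0,r)}|u_0|^2\le Ar^\beta$ for all $r\ge R_0$. Then, for $|x-x_0|\le R_0$,
\[
|u(t,x)|+t^{1/2}|\omega(t,x)|\le C_\beta\max\big\{A^{1/2}t^{(\beta-2)/4},\,A^{1/(2-\beta)}t^{a(\beta)}\big\}.
\]
\end{lemma}

\begin{proof}
We may assume $x_0=0$. Take $\gamma=1+\beta/2\in(\beta,2)$ and $R=NR_0$ with $N\ge1$. Splitting into dyadic annuli,
\[
\E(R)\le C\sum_{j\ge0}2^{-j\gamma}\int_{B(0,2^jR)}|u_0|^2\le C_\beta AR^\beta .
\]
Hence $t(1+\E(R))\le(N^{-2}+C_\beta N^{\beta-2})R^2$. This is at most $cR^2$ if $N$ is large enough in terms of $\beta$. Theorem \ref{thm:smoothing} then gives the bound $C_\beta(AR_0^\beta/t)^{1/2}$, which is the one claimed.
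\end{proof}

If $A,t\ge1$, then $R_0=(At)^{1/(2-\beta)}\ge1$, and the second term in the maximum is the larger one. This proves $(a)$.

Under the assumption of $(b)$, fix any $A>0$. Then $\int_{B(0,r)}|u_0|^2\le Ar^\beta$ for all large $r$. So the lemma applies for all large $t$, with $R_0=(At)^{1/(2-\beta)}\to\infty$. On each compact set, we get
\[
\limsup_{t\to\infty}\,t^{-a(\beta)}\sup\big(|u|+t^{1/2}|\omega|\big)\le C_\beta A^{1/(2-\beta)} .
\]
It remains to let $A\to0$.
\qed

\section{Viscous dipoles}\label{sec:dipoles}

Let $H=\{x_2>0\}$. We say that a function is \emph{admissible} if it belongs to $C_c^\infty(\R^2)$, is odd in $x_2$, and is nonnegative in $H$. Consider the equation
\begin{equation}\label{eq:nu}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega ,
\end{equation}
where $u$ is given by the Biot--Savart law and $\omega(0)$ is admissible. The solution is smooth, rapidly decreasing in $x$, and odd in $x_2$. It is nonnegative in $H$ by the maximum principle. On the axis, $\omega=u_2=0$, $\partial_2\omega\ge0$ and
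\begin{equation}\label{eq:axis}
u_1(t,s,0)=\frac1\pi\int_H\frac{y_2}{(y_1-s)^2+y_2^2}\,\omega(t,y)\,dy .
\end{equation}
The impulse $\int_Hx_2\,\omega$ is conserved. The mass and the energy,
\[
m(t):=\int_H\omega,\qquad \K(t):=\int_H|u|^2=\frac1{4\pi}\int_H\int_H\log\Big(1+\frac{4x_2y_2}{|x-y|^2}\Big)\omega(x)\omega(y)\,dx\,dy,
\]
satisfy
\[
m'=-\nu\int_\R\partial_2\omega(t,s,0)\,ds\le0,\qquad \K'=-2\nu\int_H\omega^2 .
\]

Fix $\Lambda=10^4$ and $\eps=e^{-\Lambda}$. Fix also an admissible $\Omega$ whose restriction to $H$ is supported in $B(e_2,\eps)$, is bounded by $\eps^{-2}$, and has integral $1$. We set
\[
b:=\frac{\eps^2}{3000},\qquad\kappa:=\frac{b^2\eps^2}{6}.
\]
The next result says that this dipole travels a distance of order $1/\nu$. The function $\zeta_0$ will represent the dipoles that came before it.

\begin{proposition}\label{prop:dipole}
There is $c_1>0$ with the following property. Let $K\ge1$, let $\nu$ be small enough in terms of $K$, and let $\zeta_0$ be admissible with
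\begin{equation}\label{eq:zeta0}
\int_H\zeta_0\le K\nu,\qquad\|\zeta_0\|_\infty\le\nu^{-K},\qquad\int_Hx_2\,\zeta_0\le1 .
\end{equation}
Then the solution of \eqref{eq:nu} with $\omega(0)=\Omega(\cdot+\kappa\nu^{-1}e_1)+\zeta_0$ satisfies $u_1(t_*,0)\ge b$ at some time $t_*\in[c_1/\nu,1/\nu]$.
\end{proposition}

In this setting, write $\omega=\xi+\zeta$. Here $\xi$ and $\zeta$ solve the linear equation \eqref{eq:nu}, with the same drift $u$ and with data $\Omega(\cdot+\kappa\nu^{-1}e_1)$ and $\zeta_0$. Both are odd in $x_2$ and nonnegative in $H$. By the maximum principle and \eqref{eq:Nash},
\begin{equation}\label{eq:xizeta}
\int_H\xi\le1,\qquad\|\xi\|_\infty\le\eps^{-2},\qquad\int_H\zeta\le K\nu,\qquad\|\zeta(t)\|_\infty\le\min\Big\{\nu^{-K},\frac{CK}{t}\Big\}.
\end{equation}
Moreover, $\int_Hx_2\,\omega\le3$. We assume that $K\nu\le0.01$, so that $m\le1.01$. We set $T:=\eps^2/\nu$. Below, $o(1)$ refers to the limit $\nu\to0$ with $K$ fixed.

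\begin{lemma}\label{lem:core}
Let $\nu$ be small and $0\le t\le T$. Then $\K(t)\le\Lambda$, and there is $z(t)\in\R^2$ such that
\[
\int_{H\cap B(z(t),1)}\xi(t)\ge0.99 .
\]
\end{lemma}

\begin{proof}
For $x,y\in B(e_2,\eps)$, we have $4x_2y_2/|x-y|^2\ge\eps^{-2}/2$. Since $\zeta_0\ge0$ in $H$, this gives $2\pi\K(0)\ge\Lambda-1$. By \eqref{eq:xizeta},
\[
\K(0)-\K(t)\le4\nu\int_0^T\!\!\int_H(\xi^2+\zeta^2)\le4+4K\nu^2\int_0^{1/\nu}\min\Big\{\nu^{-K},\frac{CK}{s}\Big\}\,ds=4+o(1).
\]
Hence
\begin{equation}\label{eq:Klower}
2\pi\K(t)\ge\Lambda-33 .
\end{equation}

For an upper bound, we use
\[
\frac12\log\Big(1+\frac{4x_2y_2}{|x-y|^2}\Big)\le\log^+\frac1{|x-y|}+2x_2y_2 .
\]
The last term contributes at most $18$ to $2\pi\K$. Next, for $g\ge0$ and $0<\delta\le1$,
\[
\int\log^+\frac1{|x-y|}\,g(y)\,dy\le\log\frac1\delta\int_{B(x,1)}g+\frac\pi2\delta^2\|g\|_\infty .
\]
Let $\mu(t)=\sup_z\int_{H\cap B(z,1)}\xi(t)$, so that $\mu\le1$. For $g=\xi\mathbf 1_H$ and $\delta=\eps$, the right hand side is at most $\Lambda\mu+2$. For $g=\zeta\mathbf 1_H$ and $\delta=\nu^K$, it is $o(1)$. Therefore
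\[
2\pi\K(t)\le(1+K\nu)\big(\Lambda\mu(t)+2+o(1)\big)+18 .
\]
This shows that $\K\le\Lambda$. Together with \eqref{eq:Klower}, it also gives $\mu(t)\ge1-60/\Lambda>0.99$.
\end{proof}

It follows that, on $[0,T]$, the mass of $\omega$ in $H\setminus B(z(t),1)$ is at most $0.02$, and that $m(0)-m(t)\le0.02$. We define the position $X(t)$ of the dipole by
\[
\int_H\arctan\big(x_1-X(t)\big)\,\omega(t,x)\,dx=0 .
\]
The integral is strictly decreasing as a function of $X$, and $\omega$ is continuous in time with values in $L^1$. So $X$ is well defined and continuous. Since $0.99\,\pi/4>0.02\,\pi/2$, we have
\begin{equation}\label{eq:Xz}
|X(t)-z_1(t)|\le2 .
\end{equation}
In particular, $|X(0)+\kappa/\nu|\le2$.

\begin{lemma}\label{lem:axis}
For $0\le t\le T$ and $|s-X(t)|\le1$, we have $u_1(t,s,0)\ge b$.
\end{lemma}

\begin{proof}
The bound on the impulse gives $z_2(t)\le5$. By \eqref{eq:xizeta}, the mass of $\xi$ in $B(z(t),1)\cap\{0<y_2<\eps^2/8\}$ is at most $1/4$. Hence $\xi$ has mass at least $1/2$ in the set
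\[
\{|y_1-z_1(t)|\le1,\ \eps^2/8\le y_2\le6\}.
\]
On this set, $(y_1-s)^2+y_2^2\le52$ by \eqref{eq:Xz}. Since $\omega\ge\xi\ge0$ in $H$, formula \eqref{eq:axis} gives $u_1(t,s,0)\ge\eps^2/(832\pi)\ge b$.
\end{proof}

Set $L:=4\Lambda/b^2$ and $\tau:=3L/b^2$.

\begin{lemma}\label{lem:step}
If $0\le t_0\le T-\tau$, then there is $t_1\in(t_0,t_0+\tau)$ such that $X(t_1)=X(t_0)+L$.
\end{lemma}

\begin{proof}
Let $X_0=X(t_0)$. Let $t_1$ be the first time in $[t_0,T]$ at which $|X-X_0|=L$, and set $t_1=T$ if there is no such time. Choose a smooth nondecreasing $\varphi$ on $\R$ with
\[
\varphi(s)=s-X_0\ \text{ for }|s-X_0|\le2L,\qquad|\varphi|\le3L,\qquad|\varphi''|\le2/L .
\]
Consider the localized center of mass $J(t)=\int_H\varphi(x_1)\,\omega(t,x)\,dx$. Using \eqref{eq:nu} and the identity
\[
u_1\omega=\partial_1(u_1u_2)+\tfrac12\partial_2(u_2^2-u_1^2),
\]
we obtain
\[
J'=\frac12\int_\R\varphi'(s)\,u_1(t,s,0)^2\,ds-\int_H\varphi''u_1u_2+\nu\int_H\varphi''\omega-\nu\int_\R\varphi(s)\,\partial_2\omega(t,s,0)\,ds .
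\]
Let $t\in[t_0,t_1]$. The first term is at least $b^2$, by Lemma \ref{lem:axis}. The next two are together at most $(\Lambda+3)/L\le b^2/2$ in absolute value. The last one is at least $3Lm'(t)$, because $\partial_2\omega\ge0$ on the axis. Hence
\[
J(t_1)-J(t_0)\ge\tfrac12b^2(t_1-t_0)-0.06L .
\]

On the other hand, $\varphi(x_1)=x_1-X_0$ on $B(z(t),1)$, and $|x_1-X(t)|\le3$ there. The mass of $\omega$ in $H\cap B(z(t),1)$ lies between $0.99$ and $1.01$, and the rest is at most $0.02$. Thus, on $[t_0,t_1]$,
\[
\big|J(t)-(X(t)-X_0)\big|\le0.01L+3.03+0.06L\le0.11L .
\]
Combining the two estimates,
\[
X(t_1)-X_0\ge\tfrac12b^2(t_1-t_0)-0.3L .
\]
The left hand side is at most $L$, so $t_1-t_0<\tau$. In particular $t_1<T$, and so $|X(t_1)-X_0|=L$. The same inequality excludes the value $-L$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dipole}}
Starting from $t_0=0$, we can apply Lemma \ref{lem:step} at least $\lfloor T/\tau\rfloor$ times. So $X$ advances, before time $T$, by at least
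\[
L(T/\tau-1)=2\kappa/\nu-L .
\]
For small $\nu$, it therefore changes sign. By continuity, $X(t_*)=0$ for some $t_*\le T\le1/\nu$. Lemma \ref{lem:axis} gives $u_1(t_*,0)\ge b$.

It remains to bound $t_*$ from below. The Biot--Savart velocity of a function $g$ is bounded by $C(\|g\|_1\|g\|_\infty)^{1/2}$. Hence \eqref{eq:xizeta} yields
\[
\|u(t)\|_\infty\le C\eps^{-1}+CK(\nu/t)^{1/2}.
\]
Let $\phi(x)=(1+(x_1+\kappa/\nu)^2)^{1/2}$. Then $\phi>0$, $|\nabla\phi|\le1$ and $\Delta\phi\le1$, so that $\frac{d}{dt}\int_H\phi\,\xi\le\|u\|_\infty+\nu$. Integrate up to $t_*$, and use Lemma \ref{lem:core} and \eqref{eq:Xz} at that time:
\[
0.99\,(\kappa/\nu-3)\le\int_H\phi\,\xi(t_*)\le C\eps^{-1}t_*+CK .
\]
For small $\nu$, this gives $t_*\ge c_1/\nu$, with $c_1$ independent of $K$.
\qed

\subsection{Proof of Theorem \ref{thm:sharp}, part $(a)$}
Let $U$ be the Biot--Savart velocity of $\Omega$. Since $\Omega$ has mean zero, $U$ and all its derivatives are $O(\langle y\rangle^{-2})$. For $R\ge1$, set
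\[
V:=R^{\beta-1},\qquad\rho:=R^{1-\beta/2},\qquad U_R(x):=V\,U\Big(\frac{x+\kappa Re_1}{\rho}\Big).
\]
Then $V\rho=R^{\beta/2}$ and $V\rho^2=R$. Therefore
\begin{equation}\label{eq:UR}
\|U_R\|_2\le CR^{\beta/2},\qquad\|U_R\|_\infty\le CV,\qquad|U_R|\le\frac CR\ \text{ outside }B_R^*,
\end{equation}
where $B_R^*:=B(-\kappa Re_1,\kappa R/2)$. In particular,
\begin{equation}\label{eq:URball}
\|U_R\|_{L^2(B(0,r))}\le
\begin{cases}
CR^{\beta/2}&\text{if }r\ge\kappa R/2,\\
Cr/R&\text{if }r<\kappa R/2.
\end{cases}
\end{equation}
So $U_R$ satisfies \eqref{eq:growth} with $A$ independent of $R$.

Let $v$ be the velocity of a fixed admissible vorticity $\omega_v$, possibly zero. Let $u$ be the solution of \eqref{eq:NS} with datum $v+U_R$. The field $V^{-1}u(\rho t/V,\rho x)$ solves the Navier--Stokes equations with viscosity
\[
\nu=(V\rho)^{-1}=R^{-\beta/2}.
\]
Its initial vorticity is $\Omega(\cdot+\kappa\nu^{-1}e_1)+\zeta_0$, where $\zeta_0=(\rho/V)\,\omega_v(\rho\,\cdot)$. We have
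\[
\int_H\zeta_0=\nu\int_H\omega_v,\qquad\|\zeta_0\|_\infty=R^{2-3\beta/2}\|\omega_v\|_\infty,\qquad\int_Hx_2\,\zeta_0=\frac1R\int_Hx_2\,\omega_v .
\]
Thus \eqref{eq:zeta0} holds for all large $R$, with $K$ depending only on $v$ and $\beta$. By Proposition \ref{prop:dipole}, for all large $R$ there is a time $t_R$ such that
\begin{equation}\label{eq:arrival}
c_1R^{2-\beta}\le t_R\le R^{2-\beta},\qquad u_1(t_R,0)\ge b\,R^{\beta-1}.
\end{equation}
Since $R^{\beta-1}=(R^{2-\beta})^{a(\beta)}$, the case $v=0$ proves $(a)$.
\qed

\subsection{Proof of Theorem \ref{thm:sharp}, part $(b)$}
Now $\beta\le1$, so that $V\le1$. Let $(R_j)_{j\ge1}$ be any sequence with $R_1\ge1$ and $R_{j+1}\ge4R_j$. The balls $B_{R_j}^*$ are disjoint. By \eqref{eq:UR}, the partial sums
\[
u_0^{j}:=U_{R_1}+\dots+U_{R_j}
\]
are bounded by a constant that depends neither on $j$ nor on the sequence. They converge locally uniformly, with all derivatives, to a smooth bounded divergence free field $u_0$. Summing \eqref{eq:URball} over $j$ gives $\|u_0\|_{L^2(B(0,r))}\le Cr^{\beta/2}+C$. Hence $u_0$ satisfies \eqref{eq:growth}.

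Let $u^j$ be the solution with datum $u_0^j$, and let $u_0^0=0$. We choose $R_j$ and $t_j$ inductively, so that
\begin{equation}\label{eq:ind1}
c_1R_j^{2-\beta}\le t_j\le R_j^{2-\beta},\qquad|u^j(t_j,0)|\ge bR_j^{\beta-1},
\end{equation}
and
\begin{equation}\label{eq:ind2}
|u^j(t_i,0)-u^{j-1}(t_i,0)|\le2^{-j}\,bR_i^{\beta-1}\qquad\text{for }1\le i<j .
\end{equation}
Condition \eqref{eq:ind1} can be met for every large $R_j$, by \eqref{eq:arrival} with $v=u_0^{j-1}$. Condition \eqref{eq:ind2} also holds for every large $R_j$. Indeed, $U_R$ is bounded and tends to $0$ pointwise as $R\to\infty$, so Lemma \ref{lem:stability} applies.

By the same lemma, $u^j(t_i,0)\to u(t_i,0)$ as $j\to\infty$. Summing \eqref{eq:ind2} over $j>i$, we conclude that
\[
|u(t_i,0)|\ge\tfrac12\,bR_i^{\beta-1}\ge c\,t_i^{a(\beta)}\qquad\text{for all }i .
\]
Since $t_i\to\infty$, this proves $(b)$.
\qed

\section{Lebesgue and amalgam spaces}\label{sec:amalgam}

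When the growth condition holds around every center, the local bounds become uniform. For $r>0$, set
\[
\mathcal N(r):=\sup_{x\in\R^2}\int_{B(x,r)}|u_0|^2 .
\]
The square root of $\mathcal N(r)$ is the norm of $u_0$ in the amalgam space $(L^2,L^\infty)$ at scale $r$.

\begin{proposition}\label{prop:uniform}
Let $u_0\in L^\infty$ and $0<\beta<2$. If $\mathcal N(r)=O(r^\beta)$ as $r\to\infty$, then
\[
\|u(t)\|_\infty+t^{1/2}\|\omega(t)\|_\infty=O(t^{a(\beta)})\qquad\text{as }t\to\infty .
\]
The same holds with $o$ in place of $O$, in both the hypothesis and the conclusion.
\end{proposition}

\begin{proof}
Let $A>\limsup_{r\to\infty}r^{-\beta}\mathcal N(r)$. For large $t$, Lemma \ref{lem:choice} applies at every $x_0$. It gives the bound $C_\beta A^{1/(2-\beta)}t^{a(\beta)}$.
\end{proof}

With $\beta=1$, and with \eqref{eq:linear} for bounded times, we obtain a class of data for which the question of \cite{Zelik}, \cite{Gallay} has a positive answer.

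\begin{corollary}\label{cor:bounded}
If $u_0\in L^\infty$ and $\mathcal N(r)=O(r)$, then
\[
\sup_{t>0}\|u(t)\|_\infty<\infty\qquad\text{and}\qquad\|\omega(t)\|_\infty=O(t^{-1/2})\ \text{ as }t\to\infty .
\]
\end{corollary}

This covers all bounded data in $L^{4,\infty}$, for instance those with $|u_0(x)|\lesssim\langle x\rangle^{-1/2}$. It also covers all bounded data supported in a finite union of strips.

For $2<p<\infty$, the amalgam space $(L^2,L^p)$ consists of the fields for which
\[
F(y):=\int_{B(y,1)}|u_0|^2
\]
belongs to $L^{p/2}$. It contains $L^p$.

\begin{corollary}\label{cor:amalgam}
If $2<p<\infty$ and $u_0\in L^\infty\cap(L^2,L^p)$, then
\[
\|u(t)\|_\infty+t^{1/2}\|\omega(t)\|_\infty=o(t^{p/4-1})\qquad\text{as }t\to\infty .
\]
\end{corollary}

\begin{proof}
For $r\ge1$ and any $N>0$, Fubini's theorem and H\"older's inequality give
\[
\pi\int_{B(x,r)}|u_0|^2\le\int_{B(x,2r)}F\le\int_{B(0,N)}F+Cr^{2-4/p}\,\big\|F\mathbf 1_{\{|y|>N\}}\big\|_{p/2} .
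\]
Hence $\mathcal N(r)=o(r^\beta)$ with $\beta=2-4/p$. For this value, $a(\beta)=p/4-1$, and we apply Proposition \ref{prop:uniform}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Lp}}
Assume first that $u_0\in L^p\cap L^\infty$, and let $\beta=2-4/p$. By H\"older's inequality, $\mathcal N(r)\le Ar^\beta$ for all $r>0$, with $A=C\|u_0\|_p^2$. We have
\[
\frac{\beta-2}{4}=-\frac1p,\qquad\frac1{2-\beta}=\frac p4,\qquad a(\beta)=\frac p4-1 .
\]
So Lemma \ref{lem:choice}, used at every $x_0$, gives $(a)$. Part $(b)$ follows from Corollary \ref{cor:amalgam}.

In general, Proposition \ref{prop:known} $(iii)$ shows that $u(t_0)\in L^p\cap L^\infty$ for small $t_0>0$, and that $u(t_0)\to u_0$ in $L^p$ as $t_0\to0$. We apply the previous case starting from time $t_0$. This gives $(b)$, and letting $t_0\to0$ gives $(a)$.
\qed

\section{Concluding remarks}

The constants in Theorems \ref{thm:local} and \ref{thm:smoothing} do not involve $\|u_0\|_\infty$. Boundedness of the data serves only to have a unique global solution. By Galilean invariance, the results of Section \ref{sec:amalgam} also hold with $u_0-u_\infty$ and $u-u_\infty$ in place of $u_0$ and $u$, for any constant vector $u_\infty$.

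The failure of decay in Corollary \ref{cor:threshold} is a nonlinear effect. Under \eqref{eq:growth} with $\beta=1$, the heat flow of $u_0$ is $O(t^{-1/4})$ on compact sets. The Navier--Stokes solution of Theorem \ref{thm:sharp} instead keeps returning to a fixed size at the origin.

Our optimality results concern condition \eqref{eq:growth}, in which the balls are centered at one point. The examples do not satisfy that condition uniformly in the center, because a dipole of energy $R^\beta$ is much smaller than $R$. They do not show that the exponents $4$ and $6$ in Theorem \ref{thm:Lp} are optimal, and we do not know whether they are. A counterexample for large $p$ would have to concentrate energy that is initially spread out, and not merely transport it.

\end{document}
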